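\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\renewcommand{\labelenumi}{(\theenumi)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lift}{Lift}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\J}{\mathcal{J}}

\title{Distinguished representations of complex reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
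\begin{document}
\maketitle
\begin{abstract}
We prove Jacquet's conjecture on unitary periods for $\C/\R$: an irreducible representation of $\GL_n(\C)$ is distinguished by the quasi-split unitary group if and only if it is Galois invariant.
For any real form of any complex reductive group, we compute the multiplicities of generic representations and deduce Prasad's conjecture for $\C/\R$.
\end{abstract}

\section{Introduction}
A representation is distinguished by a subgroup $H$ if it has a nonzero continuous $H$-invariant linear form.
Such forms are the local components of periods of automorphic forms.
For a quadratic extension $E/F$ of local fields, the representations of $G(E)$ distinguished by $G(F)$ are expected to be described by base change.

For unitary groups this goes back to Jacquet~\cite{Jac}.
His conjecture says that an irreducible representation of $\GL_n(E)$ is distinguished by the quasi-split unitary group exactly when it is Galois invariant.
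Feigon, Lapid and Offen~\cite{FLO} prove that the condition is necessary; the case $\C/\R$ is in the appendix by Aizenbud and Lapid.
They prove the converse for generic representations and for some other classes, such as unitarizable representations.
They also propose a refinement for all unitary groups in terms of a Witt index~\cite[\S6]{FLO}.
For generic representations they give a lower bound for the multiplicity, and Beuzart-Plessis~\cite{BP2} shows that it is always attained when $F$ is $p$-adic.

For a general group, Prasad~\cite{Pra} conjectures that the multiplicity of a generic representation is computed by the fiber of a base change map.
See~\cite{BP1} for results on $p$-adic discrete series.
For $\C/\R$, Glazer~\cite{Gla} shows that a distinguished representation is conjugate self-dual, and he bounds the multiplicity by the total number of $H$-orbits on the flag variety.
The case $H=\GL_n(\R)$ is studied in~\cite{Kem,PWZ}.

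In this paper we prove the conjectures of Jacquet and Prasad for $\C/\R$.
We show that the Witt index criterion holds at regular infinitesimal character and fails in general.
To our knowledge these questions were open.

Our starting point is Abe's treatment~\cite{Abe} of the Bruhat filtration of Casselman, Hecht and Mili\v{c}i\'c~\cite{CHM}.
He filters distributions on a flag variety by their supports, and he constructs them by deforming the inducing character along a line and removing poles.
We do this for the orbits of a real form.
Abe describes the successive quotients by twisting functors.
To reach non-generic irreducible representations we use the closely related wall-crossing functors.

Here are the statements.
Let $G$ be a connected complex reductive group, $B=TN$ a Borel subgroup, $\Delta\supset\Delta^+$ the roots and the positive roots, and $W$ the Weyl group.
Let $X^*$ and $X_*$ be the lattices of algebraic characters and cocharacters of $T$.
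A continuous character $\chi$ of $T$ is a pair $(\lambda,\mu)$ in $X^*\otimes\C$ with $\lambda-\mu\in X^*$, through $\chi(\xi(z))=z^{\langle\lambda,\xi\rangle}\bar z^{\langle\mu,\xi\rangle}$ for $\xi\in X_*$.
Let $I(\chi)$ be the normalized smooth principal series and $\pi(\chi)$ its Langlands subquotient.

First let $G=\GL_n(\C)$, so that $\lambda,\mu\in\C^n$.
We call $\pi=\pi(\lambda,\mu)$ \emph{Galois invariant} if it is isomorphic to $g\mapsto\pi(\bar g)$.
This means that the multiset of the pairs $(\lambda_i,\mu_i)$ is stable under exchange of the two entries.
In this case define integers $r(\pi)\le\tilde r(\pi)\le n/2$ by
\begin{align*}
n-2r(\pi)&=\#\{i\mid\lambda_i=\mu_i\},\\
n-2\tilde r(\pi)&=\#\{a\in\C\mid\text{$(\lambda_i,\mu_i)=(a,a)$ for an odd number of $i$}\}.
\end{align*}
The number $r(\pi)$ is the Witt index of $\pi$.

\begin{thm}[\S\ref{sec:unitary}]\label{thm:A}
Let $\pi$ be an irreducible representation of $\GL_n(\C)$ and $p+q=n$.
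\begin{enumerate}
\item If $\pi$ is distinguished by $U(p,q)$, then it is Galois invariant and $r(\pi)\le\min(p,q)$.
\item If $\pi$ is Galois invariant and $\tilde r(\pi)\le\min(p,q)$, then it is distinguished by $U(p,q)$.
\item There is a Galois invariant irreducible representation $\pi$ of $\GL_4(\C)$ with $r(\pi)=1$ which is not distinguished by $U(3,1)$.
\end{enumerate}
\end{thm}

Part (1) is in~\cite{FLO}.
The inequality in (2) is automatic when $U(p,q)$ is quasi-split, so we obtain Jacquet's conjecture.
If no pair $(a,a)$ is repeated, for example if the infinitesimal character is regular, then $r(\pi)=\tilde r(\pi)$ and the theorem decides distinction for every $U(p,q)$.
In the range $r(\pi)\le\min(p,q)<\tilde r(\pi)$ both answers occur, by (3) and Theorem~\ref{thm:B}.
We do not give a criterion for non-generic $\pi$ in this range.

Next let $G$ be arbitrary.
Let $\sigma$ be an antiholomorphic involution defining a real algebraic form $H=G^\sigma$, and let $\omega$ be a character of $H/H^0$.

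\begin{defn}
Let $\J$ be the set of $H$-conjugacy classes of the maps $j=\Int(g)|_T$, $g\in G$, whose image is $\sigma$-stable.
Put $\sigma_j=j^{-1}\sigma j$ and $S_j=T^{\sigma_j}$, and define an involution $\tau_j$ of $X^*$ by $(\tau_j\alpha)(t)=\overline{\alpha(\sigma_jt)}$.
Put $\Delta_\chi=\{\alpha\in\Delta\mid\chi\circ\alpha^\vee=1\}$, $\Delta_\chi^+=\Delta_\chi\cap\Delta^+$ and
\[
\J(\chi,\omega)=\{j\in\J\mid\text{$\chi=\omega\circ j$ on $S_j$ and $\tau_j\Delta_\chi^+=-\Delta_\chi^+$}\}.
\]
\end{defn}

The number $\#\J(\chi,\omega)$ depends only on the orbit $W\chi$, as one sees by composing $j$ with elements of $W$.

\begin{thm}[Theorem~\ref{thm:mult}, Corollary~\ref{cor:open}]\label{thm:B}
We have
\[
\dim\Hom_H(\pi(\chi),\omega)\le\#\J(\chi,\omega),
\]
with equality if $\pi(\chi)$ is generic.
The right hand side is at most the number of open $H$-orbits on $G/B$.
\end{thm}

The bound by the number of open orbits is the case of Galois pairs of a conjecture of Aizenbud and Gourevitch~\cite[\S1.4]{AG}.

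Finally assume that $H$ is quasi-split, and let $H_a$, $a\in H^1(\R,G)$, be its pure inner forms.
Prasad defines quadratic characters $\omega_a$ of $H_a$ and another quasi-split real form $H^{\mathrm{op}}$.
Let $\Lift(\pi)$ be the set of classes of $L$-parameters of $H^{\mathrm{op}}$ whose base change is the parameter of $\pi$, and let $\deg y$ be the local degree of base change at $y\in\Lift(\pi)$.
The definitions are recalled in \S\ref{sec:bc}.
Parameters of complex groups have connected centralizers, so \cite[Conjecture~2]{Pra} takes the following form.

\begin{thm}[\S\ref{sec:bc}]\label{thm:C}
Let $\pi$ be an irreducible representation of $G$.
If $\Hom_{H_a}(\pi,\omega_a)\ne0$ for some $a$, then $\Lift(\pi)\ne\emptyset$.
If $\pi$ is generic, then
\[
\sum_{a\in H^1(\R,G)}\dim\Hom_{H_a}(\pi,\omega_a)=\sum_{y\in\Lift(\pi)}\deg y.
\]
\end{thm}

The paper is arranged as follows.
The filtration is defined in \S\ref{sec:bruhat} and its successive quotients are bounded in \S\ref{sec:vanishing}.
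Invariant forms are constructed in \S\ref{sec:continuation}.
Theorem~\ref{thm:B} is proved in \S\ref{sec:mult} and Theorem~\ref{thm:C} in \S\ref{sec:bc}.
In \S\ref{sec:wall} we transfer distinction from one irreducible representation to another, and in \S\ref{sec:unitary} we deduce Theorem~\ref{thm:A}.

\subsection*{Notation}
Representations are smooth Fr\'echet representations of moderate growth and finite length, and $\Hom_H$ means continuous maps.
A German letter denotes the Lie algebra of a complex group.
We fix a compact form $K=G^c$, where the involution $c$ commutes with $\sigma$.
We also fix a nondegenerate invariant form $(\cdot,\cdot)$ on $\g$ which is positive definite on $X_*\otimes\R$.
Let $\rho$ be half the sum of the positive roots.
For a parabolic subgroup $P=MN_P$ put $\delta_P(m)=\lvert\det\Ad(m)|_{\mathfrak{n}_P}\rvert^2$.
The space $\Ind_P^GF$ consists of the smooth $f\colon G\to F$ with $f(gmn)=\delta_P(m)^{-1/2}m^{-1}f(g)$.
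For general linear groups we write this induction as a product $\times$.

\section{Principal series and the Bruhat filtration}\label{sec:bruhat}
Call a root $\alpha$ \emph{bad} for $\chi=(\lambda,\mu)$ if $\langle\lambda,\alpha^\vee\rangle$ and $\langle\mu,\alpha^\vee\rangle$ are both negative integers.
We recall Zhelobenko's classification (see~\cite{Duf}, and~\cite{VogGK} for genericity).

\begin{prop}\label{prop:Zh}
\begin{enumerate}
\item The map $\chi\mapsto\pi(\chi)$ is a bijection from the $W$-orbits of characters to the irreducible representations.
The composition factors of $I(\chi)$ depend only on $W\chi$, and $\pi(\chi)$ occurs once.
\item If no positive root is bad, then $I(\chi)$ is isomorphic to the Langlands standard module of $\pi(\chi)$.
In particular $\pi(\chi)$ is its unique irreducible quotient.
\item Counted with multiplicity, $I(\chi)$ has exactly one generic composition factor.
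The representation $\pi(\chi)$ is generic if and only if $I(\chi)$ is irreducible, if and only if no root is bad.
\end{enumerate}
\end{prop}

The map $\Int(g)|_T\mapsto HgB/B$ is a bijection from $\J$ onto the finite set of $H$-orbits on $G/B$~\cite{Mat}.
The same holds for any other Borel subgroup containing $T$.

\begin{lem}\label{lem:orbit}
Let $j=\Int(g)|_T\in\J$ and $\tau=\tau_j$.
\begin{enumerate}
\item The weights of $S_j$ on the complexified conormal space of $HgB/B$ at $gB$ are the roots in $\Delta^+\cap\tau\Delta^+$.
\item Let $P=MN_P$ be a parabolic subgroup with $T\subset M$, and assume that $\tau$ preserves the roots of $M$.
Then the stabilizer of $gP$ in $H$ is $(gMg^{-1})^\sigma\ltimes(H\cap gN_Pg^{-1})$.
It acts on the densities of the orbit at $gP$ by $\delta_P^{1/2}\circ\Int(g)^{-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $g=1$.
The complexified cotangent space of the real manifold $G/B$ has the weights $\alpha$ and $\tau\alpha$ for $\alpha\in\Delta^+$.
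That of the orbit is dual to $\g/(\mathfrak{b}\cap\sigma\mathfrak{b})$, and has the weights $\Delta^+\cup\tau\Delta^+$.
This gives (1).

In (2) we have $P\cap\sigma P=M\ltimes(N_P\cap\sigma N_P)$, which gives the stabilizer.
Let $\Sigma$ be the set of roots of $N_P$.
The cotangent weights of the orbit are $\Sigma\cup\tau\Sigma$, and those outside $\Sigma\cap\tau\Sigma$ occur in opposite pairs.
So twice their sum is $\sum_{\Sigma}\alpha+\sum_{\Sigma}\tau\alpha$.
The last two characters are complex conjugate on $M^\sigma$, and each has absolute value $\delta_P^{1/2}$.
\end{proof}

All the $\tau_j$ lie in one coset $W\tau_0$, which depends only on the inner class of $\sigma$.
The Lie algebra of $S_j$ is a real form of $\mathfrak{t}$, and the differential of $\chi$ on it is $\lambda+\tau_j\mu$.
Hence for $j\in\J(\chi,\omega)$ the involution $\tau=\tau_j$ satisfies
\begin{equation}\label{eq:tau}
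\mu=-\tau\lambda,\qquad\tau\Delta_\chi^+=-\Delta_\chi^+.
\end{equation}

\begin{lem}\label{lem:unique}
At most one involution $\tau\in W\tau_0$ satisfies \eqref{eq:tau}.
\end{lem}
\begin{proof}
If $\tau$ and $\tau'$ do, then $\tau'\tau\in W$ fixes $\lambda$ and $\mu$.
So it belongs to the Weyl group of $\Delta_\chi$.
It preserves $\Delta_\chi^+$, hence it is trivial.
\end{proof}

We say that $\chi$ is \emph{normalized} if $\re\lambda$ is dominant and $\Delta_\chi$ is the root system of the Levi subgroup $M$ of a parabolic subgroup $P\supset B$.
Every $W$-orbit contains such a character: make $(\re\lambda,\im\lambda,\re\mu)$ lexicographically dominant, and note that $\im\mu=\im\lambda$.
In this case $I(\chi)$ is the standard module.

Let $\chi$ be normalized.
List the $H$-orbits $Y_1,Y_2,\dots$ on $G/P$ so that each $Y_1\cup\dots\cup Y_i$ is closed, and let $Z_i\subset G/B$ be the inverse image of $Y_i$.
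The space $I(\chi)$ consists of the sections of a line bundle $\mathcal{L}_\chi$ on $G/B$, so linear forms on it are distributions.
Our Bruhat filtration is
\[
I_i=\{\ell\in\Hom_H(I(\chi),\omega)\mid\supp\ell\subset Z_1\cup\dots\cup Z_i\},\qquad I_0=0.
\]
The set $Z_i$ is a closed submanifold of $U_i=(G/B)\setminus\bigcup_{k<i}Z_k$, and restriction to $U_i$ is injective on $I_i/I_{i-1}$.

\section{Vanishing theorem}\label{sec:vanishing}
In this section $\chi=(\lambda,\mu)$ is normalized.
We show that transversal derivatives do not occur in $I_i/I_{i-1}$.
Positivity arguments of this kind are also used in~\cite{FLO,Gla}.

\begin{lem}\label{lem:casimir}
If $\Hom_H(I(\chi),\omega)\ne0$, then $(\lambda,\lambda)=(\tau_j\mu,\tau_j\mu)$ for all $j\in\J$.
\end{lem}
\begin{proof}
Identify $\g\otimes_\R\C$ with $\g\times\g$ by $X\mapsto(X,\sigma X)$.
Then $\Lie(H)\otimes_\R\C$ is the diagonal, and the difference of the two Casimir elements lies in the right ideal that it generates.
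This difference acts on $I(\chi)$ by $(\lambda,\lambda)-(\tau_j\mu,\tau_j\mu)$.
\end{proof}

Since $\chi$ is trivial on the coroots of $M$, it extends to a character $\chi_M$ of $M$.

\begin{thm}\label{thm:vanishing}
Assume that $I_i/I_{i-1}\ne0$.
Then there is $j=\Int(g)|_T\in\J$ with $gB\in Z_i$ and $\chi=\omega\circ j$ on $S_j$.
The group $M_j=gMg^{-1}$ is $\sigma$-stable, and the character $\omega'=\omega\cdot(\chi_M\circ\Int(g)^{-1})^{-1}$ of $M_j^\sigma$ is trivial on the identity component.
There is an injection
\[
I_i/I_{i-1}\hookrightarrow\Hom_{M_j^\sigma}(I_{M_j}(1),\omega'),
\]
where $I_{M_j}(1)$ is the principal series of $M_j$ attached to the trivial character.
\end{thm}
\begin{proof}
We use transversal symbols and Frobenius reciprocity for distributions~\cite{KV}.
Take $\ell\in I_i\setminus I_{i-1}$.
It has finite order since $G/B$ is compact.
Let $k$ be the transversal order of $\ell|_{U_i}$ along $Z_i$, and $\mathcal{N}$ the complexified conormal bundle of $Z_i$.
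The symbol of $\ell$ is a nonzero $(H,\omega)$-equivariant form on the compactly supported sections of $\mathcal{L}_\chi\otimes S^k\mathcal{N}$ over $Z_i$.

Choose an orbit $O$ which is open in the support of this symbol.
Let $j=\Int(g)|_T$ correspond to $O$, and let $\mathcal{N}'$ be the complexified conormal bundle of $O$ in $Z_i$.
Taking the symbol again, we get a nonzero equivariant form on the compactly supported sections of $\mathcal{L}_\chi\otimes S^k\mathcal{N}\otimes S^{k'}\mathcal{N}'$ over $O$, for some $k'\ge0$.
So the fiber at $gB$ has a one-dimensional quotient on which the stabilizer acts by $\omega$ times the character of the densities of $O$.
The torus acts on the fiber of $\mathcal{L}_\chi$ by $\chi\delta_B^{1/2}$.
By Lemma~\ref{lem:orbit} we obtain
\[
\chi\cdot\beta=\omega\circ j\quad\text{on $S_j$},
\]
where $\beta$ is a sum of $k+k'$ positive roots.
Differentiation gives $\lambda+\beta=-\tau_j\mu$.
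By Lemma~\ref{lem:casimir}, $2(\re\lambda,\beta)+(\beta,\beta)=0$.
Since $\re\lambda$ is dominant, $\beta=0$ and $k=k'=0$.

Now $\mu=-\tau_j\lambda$, so $\tau_j$ preserves $\Delta_\chi$ and $M_j$ is $\sigma$-stable.
The character $\omega'$ is trivial on the Cartan subgroup $j(S_j)$, hence on the identity component of $M_j^\sigma$.

We have $k=0$ for every $\ell$.
Thus $I_i/I_{i-1}$ embeds into the space of equivariant distributions on $Z_i$ itself.
Apply Frobenius reciprocity to the fibration $Z_i\to Y_i$.
The fiber over $gP$ is the flag variety of $M_j$.
Transported to $M$, the sections of $\mathcal{L}_\chi$ on this fiber form the representation $I_M(1)\otimes\chi_M\delta_P^{1/2}$.
The factor $\delta_P^{1/2}$ cancels against the densities of $Y_i$ by Lemma~\ref{lem:orbit}~(2).
This gives the injection.
\end{proof}

\section{Analytic continuation}\label{sec:continuation}
In this section we construct invariant forms.
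Let $Q=LU$ be a parabolic subgroup such that $Q$ and $L$ are $\sigma$-stable.
Let $P'=M'N'$ be a parabolic subgroup of $L$ with $P'\cap\sigma P'=M'$.
Let $F$ be an irreducible finite-dimensional continuous representation of $M'$, and take $0\ne v^*\in\Hom_{(M')^\sigma}(F,\omega)$.
The character $\nu=\delta_{P'}$ is trivial on $(M')^\sigma$.
For $t\in\C$ and $f\in\Ind_{P'U}^G(F\otimes\nu^t)$ put
\[
\ell_t(f)=\int_{H/(H\cap P'U)}\omega(h)\,v^*(f(h))\,dh.
\]
The integrand is a density by Lemma~\ref{lem:orbit}~(2).
We identify the induced spaces for different $t$ by restriction to $K$.
The next lemma is standard (cf.~\cite{Ban,BrD}).

\begin{lem}\label{lem:integral}
For $\re t\gg0$ the integral converges absolutely, and $\ell_t$ is a nonzero $(H,\omega)$-equivariant form given by a measure carried by $O=HP'U/P'U$.
It has a meromorphic continuation in $t$.
\end{lem}
\begin{proof}
Since $H\cap Q$ is parabolic in $H$, the manifold $Z=HQ/P'U$ is compact.
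Let $e$ span the top exterior power of $\mathfrak{n}'$, and put $\Phi(g)=\lvert(\Ad(g)e,\sigma\Ad(g)e)\rvert$ for $g\in HQ$.
As $\mathfrak{u}$ is orthogonal to $\mathfrak{q}$, we have $\Phi(hgmnu)=\nu(m)\Phi(g)$ for $h\in H$, $m\in M'$, $n\in N'$, $u\in U$.
For $g\in L$, we have $\Phi(g)\ne0$ exactly when $gP'g^{-1}$ is opposite to its image under $\sigma$.
So $O$ is a union of connected components of $\{\Phi\ne0\}\subset Z$.

In the compact picture, $\ell_t$ is integration over $O$ against $\Phi^t\xi$, up to the factor $\Phi(1)^{-t}$, with $\xi$ independent of $t$.
The matrix coefficients of $F$ are semialgebraic functions multiplied by complex powers of positive semialgebraic functions.
Hence so are the coefficients of $\xi$.
Convergence and continuation now follow from resolution of singularities, as in~\cite{Ati}.
\end{proof}

The following removal of poles is modeled on~\cite[\S4]{Abe}.

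\begin{lem}\label{lem:poles}
Let $\ell_t^1,\dots,\ell_t^d$ be meromorphic families of $(H,\omega)$-equivariant forms on $\Ind_{P'U}^G(F\otimes\nu^t)$, which are holomorphic and linearly independent at some $t$.
Then $\dim\Hom_H(\Ind_{P'U}^GF,\omega)\ge d$.
\end{lem}
\begin{proof}
Let $R$ be the ring of germs of holomorphic functions at $0$.
The span of the $\ell^k_t$ over $R[t^{-1}]$ has dimension $d$.
Let $E$ be the $R$-submodule of its elements which are holomorphic at $0$.
Evaluation on $d$ suitable vectors embeds $E$ into $R^d$, and $E$ contains $t^m\ell_t^k$ for large $m$.
So $E$ is free of rank $d$.
Evaluation at $t=0$ maps $E$ to $\Hom_H(\Ind_{P'U}^GF,\omega)$, with kernel $tE$.
\end{proof}

\begin{prop}\label{prop:lower}
If $I(\chi)$ is irreducible, then $\dim\Hom_H(I(\chi),\omega)\ge\#\J(\chi,\omega)$.
\end{prop}
\begin{proof}
We may assume $\J(\chi,\omega)\ne\emptyset$.
By Lemma~\ref{lem:unique}, all its elements have the same involution $\tau$.
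A generic $\tau$-fixed cocharacter defines a parabolic subgroup $Q_1=L_1U_1\supset T$.
The roots of $U_1$ are permuted by $\tau$, and those of $L_1$ are the $\alpha$ with $\tau\alpha=-\alpha$.
Choose a Borel subgroup $B_1$ with $T\subset B_1\subset Q_1$.
By Proposition~\ref{prop:Zh}~(1), $I(\chi)\simeq\Ind_{B_1}^G\chi$.

For $j=\Int(g)|_T\in\J(\chi,\omega)$, Lemma~\ref{lem:integral} applies to the $g$-conjugates of $Q_1$, $B_1\cap L_1$ and $\chi$.
It gives a meromorphic family of equivariant forms on $\Ind_{B_1}^G(\chi\delta_{B_1\cap L_1}^t)$.
For $\re t\gg0$ these forms are nonzero measures carried by the distinct orbits $HgB_1/B_1$, so they are linearly independent.
Apply Lemma~\ref{lem:poles}.
\end{proof}

\section{The space $\Hom_H(I(\chi),\omega)$}\label{sec:mult}
Theorem~\ref{thm:vanishing} reduces the upper bound to the case $\chi=1$.
We treat this case by invariant theory.
A Borel pair is a Borel subgroup together with a maximal torus in it.

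\begin{lem}\label{lem:invariants}
Let $\vartheta$ be an algebraic automorphism of $G$ with $\vartheta^2=1$, and $G'$ an open subgroup of $G^\vartheta$.
Let $\mathfrak{i}\subset S(\g^\vartheta)^{G'}$ be the ideal generated by the images of the homogeneous elements of positive degree in $S(\g)^G$.
Then $\dim S(\g^\vartheta)^{G'}/\mathfrak{i}$ is the number of $G'$-conjugacy classes of $\vartheta$-stable Borel pairs of $G$.
\end{lem}
\begin{proof}
We may assume that $(B,T)$ is $\vartheta$-stable.
Then $\mathfrak{t}^\vartheta$ is a Cartan subalgebra of $\g^\vartheta$, and its centralizer in $\g$ is $\mathfrak{t}$.
Let $W'\subset W^\vartheta$ be the image of $N_{G'}(\mathfrak{t}^\vartheta)$.
Every $\vartheta$-stable Borel pair is $G'$-conjugate to one with torus $T$, and $W^\vartheta$ permutes the latter simply transitively.
So the number of classes is $[W^\vartheta:W']$.

By Chevalley's theorem, $S(\g^\vartheta)^{G'}=S(\mathfrak{t}^\vartheta)^{W'}$.
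Since $\mathfrak{t}^\vartheta$ contains regular elements, $W^\vartheta$ is a reflection group on $\mathfrak{t}^\vartheta$ and $S(\mathfrak{t})^W\to S(\mathfrak{t}^\vartheta)^{W^\vartheta}$ is surjective~\cite[\S6]{Spr}.
Hence our quotient is the space of $W'$-invariants in the coinvariant algebra of $W^\vartheta$.
That algebra is the regular representation, so the dimension is $[W^\vartheta:W']$.
\end{proof}

\begin{lem}\label{lem:trivial}
We have $\dim\Hom_H(I(1),\omega)=\#\J(1,\omega)$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:orbit}, $\J(1,\omega)$ is the set of open $H$-orbits on $G/B$ whose stabilizers lie in $\Ker\omega$.
The group $H/H^0$ is finite abelian, so $\sum_\omega\#\J(1,\omega)$ is the number $d$ of open $H^0$-orbits.
Since $I(1)$ is irreducible, Proposition~\ref{prop:lower} applies to every $\omega$.
It is therefore enough to prove $\dim\Hom_{H^0}(I(1),\C)\le d$.

Put $\vartheta=\sigma c$ and let $\g=\g^+\oplus\g^-$ be its eigenspace decomposition.
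Identify $\g\otimes_\R\C$ with $\g\times\g$ by $X\mapsto(X,cX)$.
The complexified Lie algebras of $K$ and $H$ are then $\{(X,X)\}$ and $\{(X,\vartheta X)\}$.
The module of $K$-finite vectors in $I(1)$ is generated by a $K$-fixed vector $v_0$, so the map $u\mapsto(u\otimes1)v_0$ from $U(\g)$ to it is surjective.
Let $\ell$ be an $H^0$-invariant form.
Its pullback to $U(\g)$ determines $\ell$.
The pullback vanishes on the ideal generated by a fixed maximal ideal of the center, and on all the elements $Xu-u\,\vartheta(X)$.

Consider the subspace of $U(\g)$ spanned by this ideal and these elements.
Its associated graded space contains $S(\g)^G_+S(\g)$, $\g^-S(\g)$ and $[\g^+,S(\g)]$.
By complete reducibility under $\g^+$, the quotient of $S(\g)$ by these three subspaces is the quotient in Lemma~\ref{lem:invariants} for $G'=(G^\vartheta)^0$.
By Matsuki's correspondence~\cite{Mat}, the $G'$-classes of $\vartheta$-stable Borel pairs are in bijection with the open $H^0$-orbits.
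This gives the bound.
\end{proof}

\begin{thm}\label{thm:mult}
If $\chi$ is normalized, then $\dim\Hom_H(I(\chi),\omega)\le\#\J(\chi,\omega)$.
Equality holds if $I(\chi)$ is irreducible.
\end{thm}
\begin{proof}
Assume $I_i/I_{i-1}\ne0$ and use the notation of Theorem~\ref{thm:vanishing}.
The $H$-orbits in $Z_i$ correspond to the $M_j^\sigma$-orbits on the flag variety of $M_j$.
Those in $\J(\chi,\omega)$ correspond to the open orbits whose stabilizers lie in $\Ker\omega'$.
By Theorem~\ref{thm:vanishing} and Lemma~\ref{lem:trivial} for $M_j$, their number is at least $\dim I_i/I_{i-1}$.
Summation over $i$ gives the inequality.
The equality follows from Proposition~\ref{prop:lower}.
\end{proof}

With Proposition~\ref{prop:Zh}, this proves the first assertion of Theorem~\ref{thm:B}.

\begin{cor}\label{cor:open}
The number $\#\J(\chi,\omega)$, and hence $\dim\Hom_H(\pi(\chi),\omega)$, is at most the number of open $H$-orbits on $G/B$.
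\end{cor}
\begin{proof}
Put $\J_\tau=\{j\in\J\mid\tau_j=\tau\}$.
By Lemma~\ref{lem:unique} it suffices to bound $\#\J_\tau$.
Suppose that $\tau$ fixes a root $\alpha$.
The Cayley transform through $\alpha$ maps the set of $j\in\J_{s_\alpha\tau}$ for which $\alpha$ is noncompact onto $\J_\tau$.
So $\#\J_\tau\le\#\J_{s_\alpha\tau}$.
Repeating this, we may assume that $\tau$ fixes no root.
After conjugation by $W$ we then have $\tau\Delta^+=-\Delta^+$, and $\J_\tau$ consists of open orbits.
\end{proof}

\section{Base change}\label{sec:bc}
In this section $H$ is quasi-split, $(B,T)$ is $\sigma$-stable, and $\tau_0$ is the resulting involution of $X^*$.
We first recall the objects defined in~\cite{Pra}.

Let $Z_{\mathrm{sc}}$ be the center of the simply connected cover of the adjoint group.
The character $\omega_a$ is the composite $H_a\to H^1(\R,Z_{\mathrm{sc}})\to H^1(\R,\{\pm1\})=\{\pm1\}$, where the second map is induced by $\rho$.
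Lifting $\xi(-1)$ to $\exp(\pi\sqrt{-1}\,\xi)$, we see that
\begin{equation}\label{eq:omega}
\omega_a(j(\xi(-1)))=(-1)^{\langle2\rho,\xi\rangle}\qquad(\xi\in X_*,\ \tau_j\xi=\xi).
\end{equation}

Let $\widehat G\supset\widehat T$ be the dual group and the dual torus.
The Galois action for $H^{\mathrm{op}}$ is the pinned involution $\gamma$ of $\widehat G$ which acts on $X^*$ by $-w_0\tau_0$, where $w_0\in W$ is the longest element.
The parameter of $\pi=\pi(\lambda,\mu)$ is $\phi(z)=z^\lambda\bar z^\mu\in\widehat T$.
Its centralizer $\widehat M$ is the Levi subgroup with coroots $\Delta_\chi$.
Thus $\Lift(\pi)$ is the set of $\widehat M$-conjugacy classes of $y\in\widehat G\gamma$ such that
\begin{equation}\label{eq:lift}
y\phi(z)y^{-1}=\phi(\bar z),\qquad y^2=\phi(-1).
\end{equation}
Such a $y$ acts on $\widehat M$ as an involution.
Nearby parameters are obtained by twisting with $w\mapsto\exp(\log\lvert w\rvert\,X)$ for semisimple $X\in\widehat{\mathfrak{m}}^y$.
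So near $y$, base change is the finite map $\widehat{\mathfrak{m}}^y/\!/\widehat M^y\to\widehat{\mathfrak{m}}/\!/\widehat M$.
The degree $\deg y$ is the length of its fiber over $0$.

Let $\J_a(\chi,\omega_a)$ be the set $\J(\chi,\omega_a)$ for the group $H_a$.
Theorem~\ref{thm:C} follows from Theorem~\ref{thm:B} and the next proposition.

\begin{prop}
For every $\chi$ we have $\sum_a\#\J_a(\chi,\omega_a)=\sum_{y\in\Lift(\pi(\chi))}\deg y$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:invariants}, $\deg y$ is the number of $\widehat M^y$-classes of $y$-stable Borel pairs of $\widehat M$.
All Borel pairs of $\widehat M$ are conjugate.
So the right hand side counts the $\widehat T$-conjugacy classes of solutions of \eqref{eq:lift} which preserve the pair given by $\widehat T$ and $\Delta_\chi^+$.
Such a solution acts on $X^*$ by $-\tau$, where $\tau\in W\tau_0$ is an involution satisfying \eqref{eq:tau}.
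If there is no such $\tau$, both sides vanish.
Otherwise $\tau$ is unique.

The lattice $X^*$ with the involution $\tau$ is a direct sum of trivial, sign and regular lattices.
Let $b$ be the number of sign summands.
We show that both sides are $2^b$ if
\begin{equation}\label{eq:parity}
\langle\lambda-\mu-2\rho,\xi\rangle\in2\Z\quad\text{for all $\xi\in X_*$ with $\tau\xi=\xi$},
\end{equation}
and that both are $0$ otherwise.

Let $S$ be the real form of $T$ defined by $\tau$.
It is a product of copies of $\R^\times$, $U(1)$ and $\C^\times$, with $b$ copies of $U(1)$.
It is generated by $S^0$ and the elements $\xi(-1)$ with $\tau\xi=\xi$.
By \eqref{eq:tau} and \eqref{eq:omega}, for any $a$ and any $j$ with $\tau_j=\tau$, the condition $\chi=\omega_a\circ j$ on $S$ is equivalent to \eqref{eq:parity}.
Since $H$ is quasi-split, there is such a $j$ for $H$ itself~\cite{Rag}.
Then the $H_a$-classes of such maps are in bijection with the fiber of $H^1(\R,S)\to H^1(\R,G)$ over $a$.
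Their total number is $\#H^1(\R,S)=2^b$.
This settles the left hand side.

For the right hand side write $-\tau=w\gamma$, and put $y_0=n_w\gamma$, where $n_w$ is the Tits representative.
We have $y_0^2=n_wn_{w^{-1}}=(\rho-w\rho)(-1)$ and $w\rho=-\tau\rho$.
We must count the $t\in\widehat T$ with
\[
t\cdot y_0(t)=(\lambda-\mu-\rho-\tau\rho)(-1),
\]
modulo the elements $t'\cdot y_0(t')^{-1}$.
The image of $t\mapsto t\cdot y_0(t)$ is the common kernel of the characters $\xi\in X_*$ with $\tau\xi=\xi$.
So a solution exists exactly when \eqref{eq:parity} holds.
In that case the classes of solutions form a torsor under $H^1(\Z/2\Z,\widehat T)$, for the action of $y_0$.
A sign summand for $\tau$ contributes $\Z/2\Z$ to this group, and the other summands contribute nothing.
So there are $2^b$ classes.
\end{proof}

\section{Wall-crossing functors}\label{sec:wall}
From now on $G=\GL_n(\C)$, $K=U(n)$, $H=U(p,q)$ and $\omega=1$.

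An element of $\J$ is given by an involution $u\in S_n$ and a decomposition of $\C^n$ into lines $l_1,\dots,l_n$ with $l_i\perp l_k$ for $k\ne u(i)$.
Its class is determined by $u$ and by the signs of the Hermitian form on the lines with $u(i)=i$.
We have $\tau_j=-u$, and $S_j$ is connected.
Condition \eqref{eq:tau} has a solution exactly when $\pi=\pi(\chi)$ is Galois invariant, and then $u$ fixes exactly the $i$ with $\lambda_i=\mu_i$.
Hence, with $r=r(\pi)$,
\begin{equation}\label{eq:binom}
\#\J(\chi,1)=
\begin{cases}
\binom{n-2r}{p-r}&\text{if $\pi$ is Galois invariant and $r\le\min(p,q)$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}

For a Harish-Chandra module $V$, let $D(V)$ be the space of $\Lie(H)$-invariant linear forms on $V$.
The contravariant functor $D$ is left exact.
By the automatic continuity theorem of van den Ban and Delorme~\cite[Th\'eor\`eme~1]{BD}, every element of $D(V)$ extends continuously to the smooth globalization $V^\infty$.
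So $D(V)=\Hom_H(V^\infty,\C)$.

We label infinitesimal characters so that $I(\lambda,\mu)$ has the infinitesimal character $(\lambda,\mu)$.
Let $\kappa'-\kappa\in\Z^n$, and let $E$ be the irreducible holomorphic representation with extremal weight $\kappa'-\kappa$.
The \emph{left translation functor} $T^L_{\kappa\to\kappa'}$ takes the tensor product with $E$ and projects to the generalized infinitesimal character with first entry $\kappa'$.
The \emph{right translation functor} $T^R_{\kappa\to\kappa'}$ uses $\overline{E}$ and the second entry.
These functors are exact, and left ones commute with right ones.

\begin{lem}\label{lem:trace}
For $V$ with generalized infinitesimal character $(\kappa,\kappa')$, there is an isomorphism $D(T^L_{\kappa\to\kappa'}V)\simeq D(T^R_{\kappa'\to\kappa}V)$ which is natural in $V$.
\end{lem}
\begin{proof}
Use the identification in the proof of Lemma~\ref{lem:trivial}, and let $u\mapsto\check u$ be the anti-automorphism of $U(\g)$ extending $X\mapsto-X$.
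Here $\vartheta$ is inner, so an invariant form satisfies $\ell((z\otimes1)v)=\ell((1\otimes\check z)v)$ for central $z$.
Thus $D$ vanishes on modules with a generalized infinitesimal character whose two entries are not $W$-conjugate.
The two spaces in the lemma are therefore $D(E\otimes V)$ and $D(\overline{E^*}\otimes V)$.
Finally $E\simeq\overline{E^*}$ as representations of $U(p,q)$.
\end{proof}

Call $\kappa\in\C^n$ \emph{ordered} if the entries in each class modulo $\Z$ are consecutive and have weakly decreasing real parts.
Fix an ordered $\lambda$ with distinct entries.
Let $W_\lambda\subset S_n$ be the group which permutes the indices within each class.
For $w\in W_\lambda$, let $I(w)$ and $L(w)$ be the Harish-Chandra modules of $I(\lambda,w\lambda)$ and $\pi(\lambda,w\lambda)$.
By Proposition~\ref{prop:Zh}, $I(\lambda,w\lambda)\simeq I(w^{-1}\lambda,\lambda)$ is the standard module, and $L(w)$ is the unique irreducible quotient of $I(w)$.
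The module $L(w)$ is Galois invariant if and only if $w^2=1$.
By Theorem~\ref{thm:mult} and \eqref{eq:binom},
\begin{equation}\label{eq:zero}
D(I(w))=D(L(w))=0\qquad\text{if $w^2\ne1$.}
\end{equation}

The equivalence of Bernstein and Gelfand~\cite{BG} identifies the Harish-Chandra modules on which the center of the first factor acts by $\lambda$ with a sum of blocks of the category $\mathcal{O}$.
It sends $I(w)$ to the Verma module with highest weight $w\lambda-\rho$, and it turns right translation functors into the usual ones.
The same holds with the two factors exchanged and $w^{-1}$ in place of $w$.

For a simple reflection $s\in W_\lambda$, choose an ordered $\kappa\in\lambda+\Z^n$ with stabilizer $\{1,s\}$.
Put $\psi^R=T^R_{\lambda\to\kappa}$ and $\Theta^R=T^R_{\kappa\to\lambda}\psi^R$, and let $\varepsilon\colon\Theta^R\to\mathrm{id}$ be the adjunction map.
Define $\psi^L$ and $\Theta^L$ similarly.
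We use the following known facts.

\begin{prop}\label{prop:known}
\begin{enumerate}
\item If $ws<w$, then $\psi^RL(ws)=0$ and there is an exact sequence
\[
0\to I(ws)\to\Theta^RI(w)\xrightarrow{\varepsilon}I(w)\to0.
\]
\item If $ws<w$, then the socle of $\Theta^RL(w)$ is isomorphic to $L(w)$ and lies in $\Ker\varepsilon$.
The quotient of $\Ker\varepsilon$ by the socle is semisimple and contains $L(ws)$.
\item If $sw<w$, the same statements hold for $\psi^L$ and $\Theta^L$, with $sw$ in place of $ws$.
\item Let $\kappa\in\lambda+\Z^n$ be any ordered weight and $W_0$ its stabilizer.
If $w$ is the longest element of $W_0wW_0$, then $T^L_{\lambda\to\kappa}T^R_{\lambda\to\kappa}L(w)$ is the Harish-Chandra module of $\pi(\kappa,w\kappa)$.
\end{enumerate}
\end{prop}

See~\cite{BG} and~\cite[Chapters~7 and~8]{Hum}.
The semisimplicity in (2) is Vogan's form of the Kazhdan--Lusztig conjecture.
It is a theorem, also for non-integral $\lambda$~\cite{Vog3,Soe}.

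\begin{lem}\label{lem:two}
If $ws<w$, the image $A$ of $I(ws)\to\Theta^RI(w)\to\Theta^RL(w)$ fits into an exact sequence $0\to L(w)\to A\to L(ws)\to0$.
The same holds on the left.
\end{lem}
\begin{proof}
The cokernel is a quotient of $I(w)$, and $L(ws)$ does not occur in $I(w)$.
So $A\ne0$, and $A$ contains the socle $L(w)$.
By naturality of $\varepsilon$ we have $A\subset\Ker\varepsilon$, so $A/L(w)$ is semisimple.
The unique irreducible quotient of $A$ is $L(ws)$.
Hence $A/L(w)\simeq L(ws)$.
\end{proof}

\begin{thm}\label{thm:descent}
Let $w\in W_\lambda$ be an involution and $s$ a simple reflection such that the length of $sws$ is two less than that of $w$.
If $D(L(w))\ne0$, then $D(L(sws))\ne0$.
\end{thm}
\begin{proof}
We have $sws<sw<w$, and $sw$ is not an involution since $sws\ne w$.
By Lemma~\ref{lem:two} on the left, $I(sw)$ has a quotient $A$ with
\[
0\to L(w)\to A\to L(sw)\to0.
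\]
Since $\psi^LL(sw)=0$, the map $\psi^L\psi^RL(w)\to\psi^L\psi^RA$ is an isomorphism.
Apply Lemma~\ref{lem:trace} to $\psi^RL(w)\to\psi^RA$.
We find that the restriction map
\[
D(\Theta^RA)\to D(\Theta^RL(w))
\]
is bijective.
Take $0\ne\ell\in D(L(w))$.
As $\varepsilon\colon\Theta^RL(w)\to L(w)$ is surjective, $\ell\circ\varepsilon$ is nonzero.
Let $\tilde\ell\in D(\Theta^RA)$ be its extension.

Now consider the exact sequence
\[
0\to I(sws)\to\Theta^RI(sw)\xrightarrow{\varepsilon}I(sw)\to0,
\]
and let $C$ be the image of $I(sws)$ under the surjection $\Theta^RI(sw)\to\Theta^RA$.
If $\tilde\ell$ vanished on $C$, it would define a nonzero element of $D(I(sw))$, contrary to \eqref{eq:zero}.
So $\tilde\ell|_C\ne0$.

By naturality, $C$ lies in the kernel of $\varepsilon\colon\Theta^RA\to A$.
Hence $C\cap\Theta^RL(w)$ lies in the kernel of $\varepsilon\colon\Theta^RL(w)\to L(w)$, and $\tilde\ell$ vanishes on it.
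Thus $\tilde\ell$ induces a nonzero invariant form on
\[
A'=C/(C\cap\Theta^RL(w)).
\]
This module is the image of $I(sws)$ in $\Theta^RL(sw)$.
By Lemma~\ref{lem:two}, its composition factors are $L(sw)$ and $L(sws)$.
Since $D(L(sw))=0$, we conclude that $D(L(sws))\ne0$.
\end{proof}

\section{Unitary periods}\label{sec:unitary}
In this section we prove Theorem~\ref{thm:A}.
Part (1) follows from Theorem~\ref{thm:B} and \eqref{eq:binom}.
We keep the notation of \S\ref{sec:wall} and begin with the regular case of (2).

\begin{prop}\label{prop:regular}
Let $w\in W_\lambda$ be a product of $r\le\min(p,q)$ disjoint transpositions.
Then $D(L(w))\ne0$.
\end{prop}
\begin{proof}
Conjugation preserves $r$.
By Theorem~\ref{thm:descent} and downward induction on the length, we may assume that no $sws$ is longer than $w$.

Consider one factor $S_m$ of $W_\lambda$.
If $w(i)<w(i+1)$, then conjugation by $(i\ i{+}1)$ increases the length by two, unless $w$ fixes both $i$ and $i+1$.
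So every ascent of $w$ is between two fixed points.
It follows that $w(i)-i$ is weakly decreasing, and that $w$ is decreasing on the set where $w(i)>i$.
Hence for some $k$, the element $w$ exchanges $i$ and $m+1-i$ for $i\le k$ and fixes the other indices.

Let $W_J\subset W_\lambda$ be the subgroup which permutes only the fixed points of $w$.
It is generated by simple reflections, and $w$ is the product of the longest elements of $W_J$ and $W_\lambda$.
In particular $\{x\in W_\lambda\mid x\ge w\}=W_Jw$.
For each class modulo $\Z$, let $\lambda^{(k)}$ consist of the entries of $\lambda$ at the fixed points in that class.
Then $F_k=\pi(\lambda^{(k)},\lambda^{(k)})$ is finite-dimensional.
The transpositions of $w$ give pairs of components $\chi_i,\chi_i'$ of $(\lambda,w\lambda)$ with $\chi_i'(z)=\chi_i(\bar z)$.
Put
\[
\Pi=\chi_1\times\dots\times\chi_r\times F_1\times\dots\times F_l\times\chi_r'\times\dots\times\chi_1'.
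\]
By Weyl's character formula, the class of $\Pi$ in the Grothendieck group is $\sum_{u\in W_J}\operatorname{sgn}(u)[I(uw)]$.
In the category $\mathcal{O}$, this is the class of the generalized Verma module for $W_J$ with highest weight $w\lambda-\rho$.
That module is irreducible, because $w$ is the only $x\in W_Jw$ such that $x\lambda$ is dominant for $W_J$.
Therefore $\Pi\simeq\pi(\lambda,w\lambda)$.

Since $r\le\min(p,q)$, there is a flag of isotropic subspaces of dimensions $1,\dots,r$.
With their orthogonal complements, they define a $\sigma$-stable parabolic subgroup $Q$ with a $\sigma$-stable Levi subgroup $\GL_1^r\times\GL_{n-2r}\times\GL_1^r$.
Let $P'$ be given by an orthogonal decomposition of the middle block into nondegenerate subspaces whose dimensions are the lengths of the $\lambda^{(k)}$.
Then $(M')^\sigma$ is the product of $r$ copies of $\{(z,\bar z^{-1})\}$ and of unitary groups.
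The character $\chi_i\otimes\chi_i'$ is trivial on the $i$-th copy.
Each $F_k$ has the form $E\otimes\overline E\otimes\lvert\det\rvert^a$ with $E$ holomorphic, so it has an invariant form for every unitary group.
By Lemmas~\ref{lem:integral} and~\ref{lem:poles}, $\Pi$ is distinguished.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A} (2)]
Since $\pi$ is Galois invariant, its infinitesimal character is $(\kappa,\kappa)$ for some ordered $\kappa$.
Choose an ordered $\lambda\in\kappa+\Z^n$ with distinct entries.
Then $\pi=\pi(\kappa,w\kappa)$ with $w\in W_\lambda$, and $\pi$ determines the double coset $W_0wW_0$, where $W_0$ is the stabilizer of $\kappa$.
Take $w$ to be its longest element.
By Galois invariance the double coset is stable under inversion, so $w^2=1$.

The element $w$ is decreasing on each set $\{i\mid\kappa_i=a\}$.
So it reverses the set $\{i\mid\kappa_i=\kappa_{w(i)}=a\}$.
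It has one fixed point there if this set has odd cardinality, and none otherwise.
Thus $w$ is a product of $\tilde r(\pi)$ disjoint transpositions, and $D(L(w))\ne0$ by Proposition~\ref{prop:regular}.

By Proposition~\ref{prop:known}~(4) and Lemma~\ref{lem:trace},
\[
\Hom_H(\pi,\C)\simeq D(T^R_{\kappa\to\lambda}T^R_{\lambda\to\kappa}L(w)).
\]
As $T^R_{\lambda\to\kappa}L(w)\ne0$, the adjunction map $T^R_{\kappa\to\lambda}T^R_{\lambda\to\kappa}L(w)\to L(w)$ is nonzero, hence surjective.
So the space above contains $D(L(w))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A} (3)]
Write $[a,b]$ for the character $z^a\bar z^b$.
Let $\pi$ be the irreducible quotient of the standard module
\[
\Pi=[2,2]\times[2,2]\times[1,0]\times[0,1].
\]
It is Galois invariant and $r(\pi)=1$.
Let $F$ and $F'$ be the finite-dimensional quotients of $[2,2]\times[1,0]$ and $[2,2]\times[0,1]$.

We first show that $\pi$ is a quotient of $F\times F'$.
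There are exactly two irreducible representations of $\GL_3(\C)$ with infinitesimal character $((2,2,1),(2,2,0))$.
They are the Langlands quotient of $[2,2]\times[2,2]\times[1,0]$ and the generic representation $[2,2]\times[2,0]\times[1,2]$.
By Proposition~\ref{prop:Zh}, $[2,2]\times[1,0]\times[2,2]$ has length two.
So its proper quotient $F\times[2,2]$ is irreducible, and therefore isomorphic to $[2,2]\times F$.
We get surjections
\[
\Pi\to[2,2]\times F\times[0,1]\simeq F\times[2,2]\times[0,1]\to F\times F'.
\]
Since $\pi$ is the unique irreducible quotient of $\Pi$, it is a quotient of $F\times F'$.

It remains to show that $F\times F'$ has no invariant form for $H=U(3,1)$.
Such a form is a distribution on the Grassmannian of planes in $\C^4$, where $H$ has three orbits.
Two are open and consist of nondegenerate planes.
The stabilizer of such a plane contains the elements which act on it by a scalar $u\in U(1)$ and act trivially on its orthogonal complement.
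They act on the fiber $F\otimes F'$ by $u$.
So the distribution vanishes on the open orbits.

The degenerate planes form the third orbit, a closed real hypersurface.
The stabilizer of such a plane $V_2$ preserves the flag $V_1\subset V_2\subset V_1^\perp$, where $V_1$ is the radical of $V_2$.
In an adapted basis it contains $t_u=\operatorname{diag}(1,1,u,1)$ for $u\in U(1)$.
Its unipotent radical is a Heisenberg group, which maps onto the group of upper unipotent matrices in $\GL_2(\C)\times\GL_2(\C)$.
This radical and the $t_u$ act trivially on the real conormal line and on densities.
So the transversal symbol of a nonzero invariant distribution gives a nonzero $t_u$-invariant form on the unipotent coinvariants of $F\otimes F'$.
These coinvariants are the lowest weight line.
On the lowest weight line of $F'$, the matrix $\operatorname{diag}(z,1)$ acts by $z^{1/2}\bar z^{3/2}$.
Hence $t_u$ acts by $u^{-1}$, and no such form exists.
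\end{proof}

\end{document}
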